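\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exs}[thm]{Examples}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\ord}{\mathop{\mathrm{ord}}\nolimits}
\newcommand{\pf}{\noindent {\bf PROOF.} \quad}
\newcommand{\qed}{\hfill$\Box$}

\title{Irrationality and independence\\ of higher Mahler measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

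\begin{document}
\baselineskip=17pt
\maketitle

\noindent{\bf Abstract}: We prove that the Mahler measure of $x+x^{-1}+y+y^{-1}+k$ is irrational for all but $O((\log X)^{11})$ integers $|k|\le X$. Outside a set of polylogarithmic size, any fixed number of its higher Mahler measures satisfy no algebraic relation of a given degree. In every one-parameter family of integer polynomials, in any number of variables, the higher Mahler measures are linearly independent in the same sense. As a consequence, Boyd's conjecture implies that $L(E,2)$ and $L(E,2)/\pi^2$ are irrational for almost all elliptic curves of his family.

\medskip

\section{Introduction}

For a non-zero Laurent polynomial $P\in\C[x_1^{\pm1},\dots,x_n^{\pm1}]$, Kurokawa, Lal\'in and Ochiai \cite{KLO} introduced the higher Mahler measures
\[
m_j(P)=\int_0^1\!\cdots\!\int_0^1\log^j\left|P\left(\e^{2\pi\ii\theta_1},\dots,\e^{2\pi\ii\theta_n}\right)\right|\dd\theta_1\cdots\dd\theta_n .
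\]
Thus $m_0=1$, and $m_1=m$ is the logarithmic Mahler measure. Their multiple Mahler measure $m(P_1,\dots,P_l)$ is the mean of $\log|P_1|\cdots\log|P_l|$ over the torus. The mean of $|P|^s$ is the zeta Mahler measure of Akatsuka \cite{A},
\[
Z(s,P)=\sum_{j\ge0}m_j(P)\frac{s^j}{j!}.
\]

These integrals are studied largely because they produce special values of zeta functions and $L$-functions. The best known example is
\[
B_k=x+x^{-1}+y+y^{-1}+k .
\]
Following work of Deninger \cite{D}, Boyd \cite{Boyd} conjectured that for every integer $k\ne0,\pm4$
\begin{equation}\label{eq:boyd}
m(B_k)=r_k\,L'(E_k,0),\qquad r_k\in\Q^\times,
\end{equation}
where $E_k$ is the elliptic curve defined by $B_k=0$. Several cases have been proved; see \cite{RV,BZ}. For $k>4$ the function $Z(s,B_k)$ was computed in \cite{KLO}. Further evaluations of higher Mahler measures can be found in \cite{BBSW,Zh}.

In this work we ask what kind of numbers these are. If $P\in\Z[x]$, then $m(P)$ is zero or transcendental, by the theorem of Hermite and Lindemann. We know of no comparable statement in several variables, or for $m_j$ with $j\ge2$. We obtain one by letting the polynomial vary in a family.

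\begin{defn}
Let $D\ge1$ and let $\Theta\subset\C$ be a finite set. Complex numbers $\xi_1,\dots,\xi_q$ are $(D,\Theta)$-dependent if there is a number field $F\subset\C$ of degree at most $D$ such that $\sum c_i\xi_i=0$ for some $c_i\in\sum_{\theta\in\Theta}F\theta$, not all zero.
\end{defn}

Notice that the field $F$ is not fixed, and that the height of the relation is not bounded.

\begin{thm}\label{thm:boyd}
Fix $K,\delta\ge1$ and $\Theta$. There is a constant $C$ such that, for all $X\ge3$ and $D\ge1$, there are at most $C(D\log X)^C$ integers $|k|\le X$ for which the monomials of degree at most $\delta$ in
\[
m_1(B_k),\ m_2(B_k),\ \dots,\ m_K(B_k)
\]
are $(D,\Theta)$-dependent. The number of integers $|k|\le X$ for which $m(B_k)$ is rational is $O((\log X)^{11})$.
\end{thm}

For instance, take $\Theta=\{1,\pi,\dots,\pi^\delta\}$. Then $\pi,m_1(B_k),\dots,m_K(B_k)$ satisfy no algebraic relation over $\Q$ of degree at most $\delta$, apart from $O((\log X)^C)$ values of $k$. If (\ref{eq:boyd}) holds, we also obtain the irrationality of $L(E_k,2)$ and of $L(E_k,2)/\pi^2$ for almost all $k$.

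By a {\em family} we mean a non-zero $P\in\Z[t,x_1^{\pm1},\dots,x_n^{\pm1}]$. We write $P_k$ for its specialization at $t=k$, and we ignore the finitely many $k$ with $P_k=0$. Linear independence holds in every non-constant family. In particular, the polynomials are allowed to vanish on the torus.

\begin{thm}\label{thm:linear}
Fix a family $P$ of positive degree in $t$, an integer $K\ge1$ and $\Theta$. There is a constant $C$ such that, for all $X\ge3$ and $D\ge1$, there are at most $C(D\log X)^C$ integers $|k|\le X$ for which
\[
1,\ m_1(P_k),\ \dots,\ m_K(P_k)
\]
are $(D,\Theta)$-dependent.
\end{thm}

Both results come from a principle that passes from functions to values. Let $\mathcal{M}$ be the $\C$-algebra of germs at $t=+\infty$ generated by the functions $m(P^{(1)}_t,\dots,P^{(l)}_t)$, where the $P^{(h)}$ are families.

\begin{thm}\label{thm:general}
Let $f_1,\dots,f_q\in\mathcal{M}$ be linearly independent over the field of algebraic functions of $t$, and fix $\Theta$. There is a constant $C$ such that, for all $X\ge3$ and $D\ge1$, there are at most $C(D\log X)^C$ positive integers $k\le X$ for which $f_1(k),\dots,f_q(k)$ are $(D,\Theta)$-dependent.
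\end{thm}

The closest earlier work is the theory of values of $G$-functions near a point of expansion, due to Galochkin \cite{G}, Bombieri \cite{Bom}, the Chudnovskys \cite{CC} and Andr\'e \cite{An}. Baldi, Binyamini and Urbanik \cite{BBU} recently used $G$-functions to prove the density of algebraic Hodge generic points. In our setting, for $k>4$,
\[
m(B_k)=\log k-\sum_{j\ge1}\frac{1}{2j}\binom{2j}{j}^2k^{-2j},
\]
and the term $\log k$ is not a $G$-function of $1/k$. The classical theory does apply to differences such as $m(B_{k+h})-m(B_k)$, when $h$ is small compared with $k$. It can therefore show that exceptional integers are not close to each other. Our argument does not use the expansion at infinity. It applies an interpolation determinant, in the manner of Bombieri and Pila \cite{BP} and Laurent \cite{L}, at all the exceptional integers at once, with high multiplicities as in the Schneider--Lang method. Polylogarithmic bounds also occur in point counting on leaves of foliations \cite{Bin}, but there the heights of all coordinates are bounded.

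We stress what is not proved. We do not show that the exceptional sets are finite, we do not decide the irrationality of any particular $m(B_k)$, and we do not obtain transcendence. The statements on $L$-values depend on (\ref{eq:boyd}). Everything else is unconditional.

In Section \ref{sec:family} we attach a differential system to the higher Mahler measures of a family. Section \ref{sec:count} contains the counting argument and the proofs of Theorems \ref{thm:linear} and \ref{thm:general}. In Section \ref{sec:boyd} we use the zeta Mahler measure to show that the functions $m_j(B_t)$ are algebraically independent, and we deduce Theorem \ref{thm:boyd}. Section \ref{sec:examples} gives some applications.

\section{Higher Mahler measure in a family}\label{sec:family}

\subsection{The differential system}

Consider a system
\begin{equation}\label{eq:system}
Y'=AY,\qquad A\in M_r(\Q(t)).
\end{equation}
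We call it {\em geometric} if it is a successive extension of subquotients of Gauss--Manin connections of smooth projective varieties over $\Q(t)$. This class is closed under direct sums and duals. The dual system is $\lambda'=-\lambda A$, where $\lambda$ is a row vector. Define $A_j\in M_r(\Q(t))$ by $\lambda^{(j)}/j!=\lambda A_j$, and choose a non-zero $Q\in\Z[t]$ with $QA\in M_r(\Z[t])$. We use two known properties of geometric systems.

\begin{itemize}
\item[(R)] All singularities are regular, with rational exponents \cite{Katz}.
\item[(G)] (Galochkin's condition, for the dual system.) There are a constant $c$ and positive integers $\kappa_T\le\e^{cT}$, for $T\ge1$, such that $\kappa_TQ^jA_j\in M_r(\Z[t])$ for all $j\le T$. See \cite[Chapters II, IV and V]{An}.
\end{itemize}

\begin{prop}\label{prop:geometric}
Let $P^{(1)},\dots,P^{(l)}$ be families. For large real $t$, the function $m(P^{(1)}_t,\dots,P^{(l)}_t)$ is a coordinate of a solution of a geometric system.
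\end{prop}

\pf We write the integral as a period of a pair, following the usual argument \cite{BB}, \cite[Section 12.2]{HM}, but over $\Q(t)$.

Put $x_i=(1+\ii v_i)/(1-\ii v_i)$. For real $t$ and $v$ we have $|P^{(h)}_t|^2=\phi_h(t,v)$ with $\phi_h\in\Q(t,v)$. For $\phi>0$,
\[
\log\phi=\int_0^1\frac{(\phi-1)\dd w}{1+(\phi-1)w},
\]
and the integrand has constant sign. Hence
\[
2^l\pi^n\,m(P^{(1)}_t,\dots,P^{(l)}_t)=\int_\Sigma\omega_t,\qquad
\omega_t=\prod_{i=1}^n\frac{\dd v_i}{1+v_i^2}\prod_{h=1}^l\frac{(\phi_h-1)\dd w_h}{1+(\phi_h-1)w_h},
\]
where $\Sigma=\PP^1(\R)^n\times[0,1]^l$. The integral converges absolutely. We may assume $\omega\ne0$.

By resolution of singularities over $\Q(t)$, there is a birational morphism $\mu:\mathcal{X}\to(\PP^1)^{n+l}$ with $\mathcal{X}$ smooth and projective, and a divisor $\mathcal{E}$ with simple normal crossings on $\mathcal{X}$ that contains the exceptional locus, the zeros and poles of $\mu^*\omega$, and the preimages of $w_h=0$ and $w_h=1$. Let $\mathcal{E}_\infty$ be the polar part of $\mathcal{E}$, and let $\mathcal{E}_0$ be the union of the other components. These data extend to a smooth projective family with a relative normal crossings divisor over an open subset of the $t$-line. This subset contains an interval $(t_0,\infty)$.

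For $t>t_0$ let $\Sigma_t$ be the closure of $\mu^{-1}(\Sigma)\setminus\mathcal{E}$ in $\mathcal{X}_t(\R)$. In suitable local coordinates $\Sigma_t$ is a union of orthants, and $\mu^*\omega_t$ is a Laurent monomial times a nowhere vanishing form. Absolute convergence therefore forces $\Sigma_t$ to avoid $\mathcal{E}_\infty$. So $\Sigma_t$ is a relative cycle of the pair $(\mathcal{X}\setminus\mathcal{E}_\infty,\ \mathcal{E}_0\setminus\mathcal{E}_\infty)$. Its class is locally constant in $t$, by Ehresmann's theorem.

Thus the integral is a period of the class of $\mu^*\omega$ in the de Rham cohomology of this pair. The Gauss--Manin connection of the pair is a successive extension of subquotients of the connections of $\mathcal{X}$ and of the intersections of components of $\mathcal{E}$. It is therefore geometric. If the class of $\mu^*\omega$ is zero there is nothing to prove, and otherwise we complete it to a basis. \qed

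\medskip

Let now $f_1,\dots,f_q\in\mathcal{M}$. A product of multiple Mahler measures is a multiple Mahler measure in separate sets of variables. So each $f_i$ is a linear combination of such measures. By taking direct sums we obtain a geometric system (\ref{eq:system}), a solution $y$, and row vectors $u_i\in\Q^r$ such that
\begin{equation}\label{eq:ui}
f_i=u_iy\qquad(1\le i\le q).
\end{equation}

\subsection{Monodromy}

Fix $t_0>0$ larger than the absolute values of the zeros of $Q$. Let $\Sol$ be the space of solutions of (\ref{eq:system}) on the half-plane $\re t>t_0$. Let $G\subset\mathrm{GL}(\Sol)$ be the Zariski closure of the monodromy group, and let $G^\circ$ be its identity component.

\begin{lem}\label{lem:monodromy}
Suppose that the functions (\ref{eq:ui}) are linearly independent over the algebraic functions. Then for every sufficiently large real $t$ and every non-zero $(c_1,\dots,c_q)\in\C^q$ there is $g\in G^\circ$ with $\sum c_iu_i(gy)(t)\ne0$.
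\end{lem}

\pf Choose a basis $g_1y,\dots,g_hy$ of the span of $G^\circ y$, and consider the $q\times h$ matrix $(u_i\,g_\nu y)$. Its entries lie in the Picard--Vessiot field of the system over $\C(t)$. By (R) and Schlesinger's theorem, $G$ is the differential Galois group, so the elements of this field fixed by $G^\circ$ are algebraic functions \cite[Chapters 1 and 5]{PS}.

The left kernel of the matrix is stable under $G^\circ$. Hence its basis in reduced echelon form has algebraic entries. A non-zero vector of that basis would give a relation among the $f_i$. So the kernel is zero, and some $q\times q$ minor is not identically zero.

By (R), near infinity this minor is a polynomial in $\log t$ whose coefficients are convergent Puiseux series in $1/t$. It is thus asymptotic to a non-zero multiple of some $t^\rho\log^jt$, and it does not vanish for large real $t$. \qed

\subsection{Growth at infinity}

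\begin{lem}\label{lem:growth}
If the family $P$ has degree $e\ge1$ in $t$, then $m_j(P_t)\sim(e\log t)^j$ as $t\to+\infty$. In particular, the functions $m_j(P_t)$, $j\ge0$, are linearly independent over the algebraic functions.
\end{lem}

\pf Write $\|R\|$ for the Euclidean norm of the coefficients of a Laurent polynomial $R$, and fix $1\le p<\infty$. We claim that $\log|R|-\log\|R\|$ is bounded in $L^p$ of the torus, uniformly over non-zero $R$ with bounded exponents.

Indeed, $\log|x-\alpha|-\log^+|\alpha|$ is bounded in $L^p$ of the circle, uniformly in $\alpha\in\C$. So $\log|R|$ differs from its mean over $x_n$ by a function bounded in $L^p$. This mean is $\frac12\log R_1+O(1)$, where $R_1$ is the sum of the squared absolute values of the coefficients of $R$ as a polynomial in $x_n$. On the torus $R_1$ is a Laurent polynomial in $x_1,\dots,x_{n-1}$ with bounded exponents, and $\|R_1\|\asymp\|R\|^2$. The claim follows by induction on $n$.

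Since $\log\|P_t\|=e\log t+O(1)$, we obtain the asymptotic formula. In a sum $\sum a_j(t)m_j(P_t)$ with algebraic $a_j$, the non-zero terms have orders of growth $t^{\rho_j}\log^jt$. These are distinct, so the terms cannot cancel. \qed

\section{Counting exceptional integers}\label{sec:count}

\subsection{The main estimate}

Fix a geometric system (\ref{eq:system}) of rank $r$ and a solution $y\in\Sol$.

\begin{defn}
An integer $k>t_0$ is $D$-exceptional if there are a number field $F_k\subset\C$ of degree at most $D$ and a row vector $\ell_k\in F_k^r$ such that
\[
\ell_k\,y(k)=0,\qquad\mbox{but}\qquad\ell_k\,(gy)(k)\ne0\ \mbox{ for some }g\in G^\circ.
\]
\end{defn}

\begin{prop}\label{prop:count}
There is $X_0$ such that, for all $X\ge X_0$ and $D\ge1$, the interval $[X,2X]$ contains at most $(D^2\log X)^{2r+2}$ integers that are $D$-exceptional.
\end{prop}

The idea is to regard each relation $\ell_k$ as an initial condition for the dual system. The resulting solutions have algebraic Taylor coefficients. They all lie in one hyperplane, while their orbits under monodromy do not. Hence forms of high degree in these solutions satisfy many more linear relations over $\C$ than their algebraic structure accounts for. This makes a non-zero determinant too small.

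\medskip

\pf We may assume $X>\max(4,2t_0)$. Set
\[
\Lambda=D^2\log X,\qquad L=\left\lceil\Lambda^{1+1/(4r+2)}\right\rceil,\qquad N=(2L+1)^r .
\]
Then $N^2L\le\Lambda^{2r+2}$ for large $X$. Suppose that $[X,2X]$ contains at least $N^2L$ exceptional integers. We will reach a contradiction when $X$ is large, independently of $D$.

Scale each $\ell_k$ so that its entries are algebraic integers. Let $\lambda_k$ be the solution of the dual system on $\re t>t_0$ with $\lambda_k(k)=\ell_k$. Near $k$,
\begin{equation}\label{eq:taylor}
\lambda_k(t)=\ell_k\sum_{j\ge0}A_j(k)(t-k)^j .
\end{equation}
The product of a solution of the dual system with an element of $\Sol$ is constant, so we may view $\lambda_k$ as an element of $\Sol^*$. Then $\lambda_k$ lies in the hyperplane $y^\perp$, and its $G^\circ$-orbit does not.

By a {\em form} we mean a homogeneous polynomial $R\in\C(t)[Y_1,\dots,Y_r]$. We write $R[\lambda]$ for the function $R(t,\lambda(t))$. For a set $S$ of exceptional integers, let $a_d(S)$ be the dimension over $\C(t)$ of the space of tuples $(R[\lambda_k])_{k\in S}$, where $R$ runs over the forms of degree $d$.

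\begin{lem}\label{lem:prune}
There is a non-empty set $S$ of exceptional integers in $[X,2X]$ with the following property. If $R$ is a form of degree at most $2L$ and $R[\lambda_k]\ne0$ for one $k\in S$, then $R[\lambda_k]\ne0$ for at least $NL$ elements $k\in S$.
\end{lem}

\pf (of Lemma) Start with all the exceptional integers in $[X,2X]$. If a form $R$ of degree $d$ violates the property, delete the $k$ with $R[\lambda_k]\ne0$. This removes fewer than $NL$ integers. It lowers $a_d$, and it raises none of the other dimensions. Since $a_0+\dots+a_{2L}\le N$, the process stops after at most $N$ steps, and fewer than $N^2L$ integers have been deleted. \qed

\medskip

Fix such a set $S$. Let $b_d$ be the dimension of the span of the tensors $\lambda_k^{\otimes d}$, $k\in S$, over $\C$.

\begin{lem}\label{lem:hilbert}
There is $d\le2L$ such that $a_d(S)/b_d\ge L/\log N$.
\end{lem}

\pf (of Lemma) Let $W\subset\PP(\Sol^*)$ be the union of the Zariski closures of the $G^\circ$-orbits of the $\lambda_k$, $k\in S$. Let $H$ be its Hilbert function. The orbits are irreducible, and none of them lies in $y^\perp$. So the linear form $y$ is not a zero divisor in the homogeneous coordinate ring of $W$. Since $y$ vanishes at every $\lambda_k$,
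\[
b_d\le H(d)-H(d-1)\le H(d)\log\frac{H(d)}{H(d-1)}.
\]
We have $H(L)\ge1$ and $H(2L)\le N$. So for some $d$ with $L<d\le2L$ the last logarithm is at most $(\log N)/L$.

It remains to see that $H(d)\le a_d(S)$. Choose a $\C(t)$-basis, with polynomial coefficients, of the forms $R$ of degree $d$ such that $R[\lambda_k]=0$ for all $k\in S$. At a general point $t_1$ of the half-plane these forms remain linearly independent. Identify $\Sol^*$ with $\C^r$ by evaluation at $t_1$. By analytic continuation, each $R(t_1,\cdot)$ vanishes on the monodromy orbits of the $\lambda_k$, and hence on $W$. Thus the ideal of $W$ has codimension at most $a_d(S)$ in degree $d$. \qed

\medskip

Fix this $d$, and write $a=a_d(S)$ and $b=b_d$. Choose monomials $M_1,\dots,M_a$ of degree $d$ whose tuples $(M_\nu[\lambda_k])_{k\in S}$ are linearly independent over $\C(t)$. For a large integer $n$ put
\[
T=\lceil2n/L\rceil,\qquad V_n=\bigoplus_{0\le i<n,\ 1\le\nu\le a}\C\,t^iM_\nu .
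\]
We will let $n\to\infty$ with everything else fixed. Below, $C_0$ denotes a quantity that may depend on $X$, $D$ and the $\ell_k$, but not on $n$.

\begin{lem}\label{lem:zero}
If $n$ is large, there is no non-zero $R\in V_n$ such that $\ord_{t=k}R[\lambda_k]\ge T$ for all $k\in S$.
\end{lem}

\pf (of Lemma) This is the classical argument with the Fuchs relation; compare \cite{BeB}. Suppose that $R$ exists. The functions $R[\lambda]$, $\lambda\in\Sol^*$, span a non-zero complex vector space of dimension at most $N$, which is stable under monodromy. Let $\mathcal{W}$ be the Wronskian of a basis.

Monodromy multiplies $\mathcal{W}$ by constants. By (R), in sectors we have $\mathcal{W}=O(|t-p|^{-C_0})$ near each zero $p$ of $Q$, and $\mathcal{W}=O(|t|^{Nn+C_0})$ near infinity, with $C_0$ independent of $R$. Therefore
\[
\mathcal{W}=\mathcal{W}_0(t)\prod_p(t-p)^{\rho_p},
\]
where $\mathcal{W}_0$ is a polynomial that does not vanish at any $p$, and
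\[
\re\rho_p\ge-C_0,\qquad\deg\mathcal{W}_0+\sum_p\re\rho_p\le Nn+C_0 .
\]
Hence $\deg\mathcal{W}_0\le Nn+O(1)$.

On the other hand, by Lemma \ref{lem:prune}, $R[\lambda_k]$ is a non-zero function for at least $NL$ elements $k\in S$. At each of them $\ord_{t=k}\mathcal{W}\ge T-N$. Thus
\[
\deg\mathcal{W}_0\ge NL(T-N)\ge2Nn-N^2L,
\]
which is a contradiction for large $n$. \qed

\medskip

Consider the matrix with columns indexed by the $an$ forms $R=t^iM_\nu$ and rows indexed by the pairs $(k,j)$ with $k\in S$ and $0\le j<T$. Its entry is the coefficient of $(t-k)^j$ in $R[\lambda_k]$. By Lemma \ref{lem:zero} it has a non-zero $an\times an$ minor $\Delta$. This minor lies in the compositum $F$ of the fields $F_k$. We estimate the average of $\log|\tau\Delta|$ over the embeddings $\tau:F\to\C$ in two ways.

\medskip\noindent{\em The lower bound.} By (\ref{eq:taylor}) and (G), the row $(k,j)$ becomes integral after multiplication by the non-zero integer $\kappa_T^dQ(k)^T$. The logarithm of its absolute value is at most
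\[
2cLT+T\log|Q(k)|\le c_1n\log X
\]
for large $n$, where $c_1$ depends only on the system. The norm of a non-zero algebraic integer has absolute value at least $1$. Hence
\begin{equation}\label{eq:lower}
\frac{1}{[F:\Q]}\sum_\tau\log|\tau\Delta|\ge-c_1an^2\log X .
\end{equation}

\medskip\noindent{\em The upper bound.} Fix $\tau$. By (\ref{eq:taylor}), applying $\tau$ to the row $(k,j)$ replaces $\lambda_k$ by the solution $\lambda_k^\tau$ of the dual system that takes the value $\tau\ell_k$ at $k$. Put $w=(t-3X/2)/X$. The disc $|w|\le1$ lies in the half-plane $\re t>t_0$, and on it
\[
|R[\lambda_k^\tau]|\le C_0(3X)^n
\]
for every column $R$. The circle $|t-k|=X/4$ has radius at least $1$ and lies in $|w|\le3/4$. By Cauchy's inequality, all entries of the conjugate matrix are at most $C_0(3X)^n$ in absolute value.

Call the row $(k,j)$ {\em principal} if $\tau$ is the identity on $F_k$. Let $p=p(\tau)$ be the number of principal rows of the minor. Choose $k_1,\dots,k_b\in S$ and constants $\gamma_{k,h}$ with
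\[
\lambda_k^{\otimes d}=\sum_{h=1}^b\gamma_{k,h}\,\lambda_{k_h}^{\otimes d}\qquad(k\in S).
\]
Expand $R[\lambda_{k_h}]=\sum_{e\ge0}\beta_{h,e}(R)w^e$, so that $|\beta_{h,e}(R)|\le C_0(3X)^n$. A principal row $(k,j)$ equals
\[
\sum_{h=1}^b\sum_{e\ge0}\gamma_{k,h}\,\varepsilon_{k,j,e}\,\beta_{h,e},
\]
where $\varepsilon_{k,j,e}$ is the coefficient of $(t-k)^j$ in $w^e$. Cauchy's inequality gives $|\varepsilon_{k,j,e}|\le(3/4)^e$.

Expand the determinant by linearity in its principal rows. A term vanishes unless its $p$ pairs $(h,e)$ are distinct. In that case the sum of the indices $e$ is at least
\[
\sum_{i=0}^{p-1}\left\lfloor\frac ib\right\rfloor\ge\frac{p^2}{2b}-p .
\]
Write $(3/4)^e$ as the product of two factors $(\sqrt3/2)^e$. We use one for this saving and the other to sum the series. This yields
\[
|\tau\Delta|\le(an)!\,\left(C_0(3X)^n\right)^{an}\left(\frac{\sqrt3}{2}\right)^{p^2/(2b)-p},
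\]
and therefore
\begin{equation}\label{eq:upper}
\log|\tau\Delta|\le an^2\log(3X)-\frac{p(\tau)^2}{15b}+o(n^2).
\end{equation}

\medskip\noindent{\em Comparison.} Each row $(k,j)$ is principal for a proportion $1/[F_k:\Q]\ge1/D$ of the embeddings. So the average of $p(\tau)$ is at least $an/D$, and the average of $p(\tau)^2$ is at least $(an/D)^2$. We average (\ref{eq:upper}), compare with (\ref{eq:lower}), divide by $an^2$, and let $n\to\infty$. The quantity $C_0$ disappears, and with it the heights of the $\ell_k$. We are left with
\[
\frac{a}{15\,bD^2}\le\log(3X)+c_1\log X .
\]
By Lemma \ref{lem:hilbert}, this gives
\[
\frac{L}{r\log(2L+1)}\le15(c_1+2)\Lambda .
\]
Since $L\ge\Lambda^{1+1/(4r+2)}$, this is false when $\Lambda$ is large. As $\Lambda\ge\log X$, Proposition \ref{prop:count} follows. \qed

\subsection{Proofs of Theorems \ref{thm:general} and \ref{thm:linear}}

\pf (of Theorem \ref{thm:general}) Write $f_i=u_iy$ as in (\ref{eq:ui}). The vector $y_\Theta=(\theta y)_{\theta\in\Theta}$ solves the direct sum of $|\Theta|$ copies of the system. This sum is geometric of rank $r'=r|\Theta|$, and its monodromy acts diagonally.

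Suppose that $\sum c_if_i(k)=0$, where the $c_i=\sum_\theta c_{i,\theta}\theta$ are not all zero and the $c_{i,\theta}$ lie in a number field of degree at most $D$. Put $\ell_k=(\sum_ic_{i,\theta}u_i)_{\theta\in\Theta}$. Then
\[
\ell_k\,(gy_\Theta)(k)=\sum_ic_iu_i(gy)(k)\qquad(g\in G^\circ).
\]
This vanishes for $g=1$. By Lemma \ref{lem:monodromy} it is non-zero for some $g$, as soon as $k$ exceeds a bound that is independent of the relation. So $k$ is $D$-exceptional. Summing Proposition \ref{prop:count} over dyadic intervals, we see that the number of such $k\le X$ is
\begin{equation}\label{eq:explicit}
O\left(D^{4r'+4}(\log X)^{2r'+3}\right).
\end{equation}
\qed

\medskip

\pf (of Theorem \ref{thm:linear}) For $k>0$ combine Theorem \ref{thm:general} with Lemma \ref{lem:growth}. For $k<0$ replace $t$ by $-t$. \qed

\section{The case $P=x+x^{-1}+y+y^{-1}+k$}\label{sec:boyd}

\subsection{The monodromy of $Z(s,B_t)$}

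Put $z=16/t^2$. By \cite[Section 6.1]{KLO}, for $t>4$,
\begin{equation}\label{eq:3F2}
Z(s,B_t)=\left(\frac{16}{z}\right)^{s/2}{}_3F_2\left(\left.\begin{array}{c}-\frac s2,\ \frac{1-s}2,\ \frac12\\ 1,\ 1\end{array}\right|z\right).
\end{equation}
This formula lets us treat all the higher Mahler measures together.

\begin{thm}\label{thm:functional}
The functions $m_1(B_t),m_2(B_t),\dots$ on $(4,\infty)$ are algebraically independent over $\C(t)$.
\end{thm}

\pf We regard $Z=Z(s,B_t)$ and $m_j=m_j(B_t)$ as functions of $z\in(0,1)$. Let $\OO$ be the ring of convergent power series in $s$. Let $\HH$ be the free $\OO$-module of rank $3$ formed by the solutions of the hypergeometric equation of (\ref{eq:3F2}), multiplied by $(16/z)^{s/2}$. Put
\[
\Phi(\rho)=\left(\frac{16}{z}\right)^{s/2}\sum_{j\ge0}\frac{(\rho-\frac s2)_j(\rho+\frac{1-s}2)_j(\rho+\frac12)_j}{(\rho+1)_j^3}\,z^{j+\rho}.
\]
By the method of Frobenius, $Z=\Phi(0)$, $Z^*=\Phi'(0)$ and $\frac12\Phi''(0)$ form a basis of $\HH$.

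The monodromy operators $T_0$ and $T_1$ around $z=0$ and $z=1$ are $\OO$-linear, and they are unipotent modulo $s$. Let $N_i=(\log T_i)/(2\pi\ii)$. Then $N_0=U-s/2$, where
\[
UZ=0,\qquad UZ^*=Z,\qquad U\left(\tfrac12\Phi''(0)\right)=Z^*.
\]
At $z=1$ the equation has two holomorphic solutions and one solution of exponent $1+s$. So for small $s\ne0$ the operator $N_1$ is diagonalizable with eigenvalues $0,0,s$. Hence $N_1^2=sN_1$ identically, and this implies
\begin{equation}\label{eq:ad}
(\mathrm{ad}\,N_1)^3=s^2\,\mathrm{ad}\,N_1 .
\end{equation}

Fix $K\ge1$. Let $\mathcal{G}$ be the Zariski closure of the monodromy group acting on the finite-dimensional complex vector space $\HH/s^{K+1}\HH$, and let $\mathfrak{g}$ be its Lie algebra. Since $T_0$ and $T_1$ are unipotent on this space, $\mathfrak{g}$ contains $N_0$ and $N_1$. We have $\mathrm{ad}\,N_0=\mathrm{ad}\,U$, so (\ref{eq:ad}) shows that $\mathfrak{g}$ contains
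\[
s^{2j}[U,N_1]\qquad\mbox{and}\qquad s^{2j}[U,[U,N_1]]\qquad(j\ge0).
\]
As $Z=1$ at $s=0$, we can write $N_1Z=sE$ with $E\in\HH$. Using $UZ=0$, we find that $\mathfrak{g}Z$ contains
\begin{equation}\label{eq:tangent}
s^{2j+1}\,UE\qquad\mbox{and}\qquad s^{2j+1}\,U^2E\qquad(j\ge0).
\end{equation}

In terms of the basis above, $U^2E=uZ$ and $UE=uZ^*+vZ$ for some $u,v\in\OO$. We claim that $u(0)\ne0$. The function $E|_{s=0}$ is obtained by applying the logarithm of the monodromy at $z=1$ to $m_1$. Now
\begin{equation}\label{eq:derivative}
z\frac{\dd m_1}{\dd z}=-\frac12\,\varpi(z),\qquad\varpi(z)={}_2F_1\left(\tfrac12,\tfrac12;1;z\right),
\end{equation}
and $\varpi(z)+\pi^{-1}\varpi(1-z)\log(1-z)$ is holomorphic at $z=1$. Therefore
\[
z\frac{\dd}{\dd z}\,E|_{s=0}=\frac{\varpi(1-z)}{2\pi}\sim-\frac{\log z}{2\pi^2}\qquad(z\to0).
\]
So $E|_{s=0}$ involves $\log^2z$, which proves the claim.

Consider the quotient $\eta=UE/U^2E=v/u+Z^*/Z$. The term $j=1$ of $\Phi$ gives
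\[
\eta=\frac vu+\log z+\left(\frac14-\frac{3s}{8}-\frac{s^2}{8}\right)z+O(z^2).
\]
Hence $\partial\eta/\partial s$ at $s=0$ is a non-constant analytic function of $z$. Let $z_0\in(0,1)$ be any point where it does not vanish.

At $z=z_0$ the series $uZ$ is a unit of $\OO$, and $\eta-\eta|_{s=0}$ has order exactly $1$ in $s$. So the values at $z_0$ of the vectors (\ref{eq:tangent}) have linear combinations of every positive order in $s$. They therefore span $s\C[s]/(s^{K+1})$. This means that the morphism
\[
\mathcal{G}\longrightarrow1+s\C[s]/(s^{K+1}),\qquad g\longmapsto(gZ)(z_0),
\]
has surjective differential at the identity. Its image is thus Zariski dense.

Suppose that $\Psi(z,m_1,\dots,m_K)=0$ for a polynomial $\Psi$. The relation persists under analytic continuation, so $\Psi(z_0,\cdot)$ vanishes on the image of this morphism and is identically zero. Since there are infinitely many admissible $z_0$, we conclude that $\Psi=0$. Finally, $\C(t)$ is algebraic over $\C(z)$. \qed

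\subsection{Proof of Theorem \ref{thm:boyd}}

\pf The substitution $(x,y)\mapsto(-x,-y)$ shows that $m_j(B_{-k})=m_j(B_k)$, so we may assume $k>4$. By Theorem \ref{thm:functional}, the monomials of degree at most $\delta$ in $m_1(B_t),\dots,m_K(B_t)$ are linearly independent over the algebraic functions. They belong to $\mathcal{M}$, so the first assertion follows from Theorem \ref{thm:general}.

For the second assertion we take $f_1=1$, $f_2=m(B_t)$, $\Theta=\{1\}$ and $D=1$. By (\ref{eq:derivative}), $tf_2'=\varpi(16/t^2)$ satisfies the pull-back of the Picard--Fuchs equation of the Legendre family. Hence $(1,f_2,f_2',f_2'')$ solves a system of rank $4$ which is a successive extension of that equation and trivial ones. This system is geometric, and (\ref{eq:explicit}) with $r'=4$ gives $O((\log X)^{11})$. \qed

\section{Further examples}\label{sec:examples}

\subsection{Special values of $L$-functions}

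\begin{cor}
Among the integers $|k|\le X$ for which (\ref{eq:boyd}) holds, the number $L(E_k,2)/\pi^2$ is irrational with $O((\log X)^{11})$ exceptions. For each fixed integer $j$, the number $\pi^jL(E_k,2)$ is irrational with $O((\log X)^C)$ exceptions.
\end{cor}

\pf By the functional equation, $L'(E_k,0)$ is a non-zero rational multiple of $L(E_k,2)/\pi^2$. Apply Theorem \ref{thm:boyd}, with $\Theta=\{1,\pi^{j+2}\}$ for the second statement. \qed

\medskip

By Theorem \ref{thm:linear}, the same reasoning applies to every other one-parameter family of integer polynomials whose Mahler measures are conjectured to be rational multiples of $L$-values, such as those in \cite{Boyd}.

\subsection{Identities between two families}

Many known identities state that two Mahler measures have a rational ratio. Such identities cannot occur often unless they hold identically.

\begin{cor}
Let $R_1,R_2\in\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$. Either $m(t+R_1)=m(t+R_2)$ for all large real $t$, or the ratio $m(k+R_1)/m(k+R_2)$ is irrational for all but $O((\log X)^C)$ positive integers $k\le X$.
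\end{cor}

\pf For large $t$ we have $m(t+R_i)=\log t+h_i(1/t)$, with $h_i$ holomorphic at $0$. Suppose that $m(t+R_1)=\rho(t)\,m(t+R_2)$ for an algebraic function $\rho$. Then $(1-\rho)\log t$ is a Puiseux series in $1/t$, so $\rho=1$. Otherwise the two functions are linearly independent over the algebraic functions, and Theorem \ref{thm:general} applies. \qed

\subsection{Other families}

\begin{exs}
Fix $j\ge1$. By Theorem \ref{thm:linear}, each of the numbers
\[
m_j(x+y+k),\qquad m_j\left(1+k\prod_{1\le h\ne i\le n}\left(1-\frac{x_h}{x_i}\right)\right),\qquad m_j\left(x^3+y^3+1-kxy\right)
\]
is irrational for all but $O((\log X)^C)$ integers $|k|\le X$. The first two families are considered in \cite[Section 6]{KLO}, the second in connection with Dyson's integral. The third is the Hesse family of \cite{Boyd,RV}.
\end{exs}

\begin{rem}
The bounds are polynomial in $D$, so we may take $D$ to be a small power of $X$. Thus for every non-constant family $P$ and every $j\ge1$ there is $\varepsilon>0$ such that, for all but $O(X^{1/2})$ integers $|k|\le X$, the number $m_j(P_k)$ is either transcendental or algebraic of degree greater than $X^\varepsilon$.
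\end{rem}

\end{document}
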